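# Time averages of the three-dimensional Navier–Stokes equations: convergence almost everywhere, divergence on an open set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foias, Rosa and Temam proved that time averages of Leray–Hopf solutions converge almost everywhere with respect to any invariant measure on trajectories. We extend their theorem to unbounded observables such as the dissipation rate, with a single exceptional set. Our main result shows that the exceptional set cannot be removed and can be large. In every smooth bounded domain, and for every viscosity, there are a smooth steady force and an open set of initial data for which no Leray–Hopf solution has a mean energy or a mean dissipation rate. The proof realizes arbitrary quadratic vector fields, to any accuracy, on attracting invariant manifolds of the Navier–Stokes equations.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded connected open set with smooth boundary. We consider
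$$u_t-\nu\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0, \tag{1}$$
with $f\in L^2$ independent of time. As usual, $H$ and $V$ are the closures of the divergence-free test fields in $L^2$ and $H^1_0$, and $P$ is the projection onto $H$. We write $A=-P\Delta$, $D(A)=H^2\cap V$ and $B(u,v)=P(u\cdot\nabla v)$, and $\|\cdot\|$ is the $L^2$ norm. Replacing $f$ by $Pf$ changes only the pressure.

Leray–Hopf solutions are understood as in [FRT15]. In particular, they satisfy the energy inequality from time $0$ and from almost every later time. An *invariant Vishik–Fursikov measure* is a Borel probability measure on weakly continuous trajectories that is invariant under time translations and carried by Leray–Hopf solutions. Put
$$\langle\Phi\rangle_T=\frac1T\int_0^T\Phi(u(t))\,dt .$$

### Previous results

The main theorem of Foias, Rosa and Temam [FRT15] is the following. For each invariant Vishik–Fursikov measure $\rho$ and each bounded Borel $\Phi:H\to\mathbb R$, the averages $\langle\Phi\rangle_T$ converge for $\rho$-almost every $u$. For weakly continuous $\Phi$, the null set can be chosen independently of $\Phi$. They deduce that the statistical solution defined by a generalized limit is almost surely independent of the choice of that limit. See [FRT19] for the surrounding theory and [FFH] for compressible fluids.

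These results leave open whether averages converge for every solution, or for typical initial data in a sense that does not refer to an invariant measure. Two other lines of work bear on that question.

* Cadiot [Ca] recently gave a computer-assisted proof of a horseshoe for Kolmogorov flow on $\mathbb T^2$ at one viscosity, and lifted it to $\mathbb T^d$. By a standard symbolic argument, a horseshoe contains individual orbits along which some averages diverge. It is a set of saddle type, so this argument gives no open set of data. That work does not treat no-slip boundaries.
* Vakulenko [V1, V2] used Poláčik's method [Po] to realize arbitrary finite-dimensional dynamics in two-dimensional thermal convection. His construction relies on the temperature equation.

To my knowledge, neither divergence on an open set of data nor a realization theorem was known for (1).

### New results

Fix $\Omega$, $\nu>0$ and an open ball $\mathcal B$ with $\overline{\mathcal B}\subset\Omega$.

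**Theorem 1 (divergence on an open set).** *There exist $f\in C_c^\infty(\mathcal B;\mathbb R^3)$, steady solutions $u_\pm$ of (1), numbers $0<s_0<s_1<1$, and a nonempty open set $\mathcal O\subset H$ with the following properties.*

1. *For every Leray–Hopf solution with $u(0)\in\mathcal O$, and every continuous $\Phi:V\to\mathbb R$ with $|\Phi(v)|\le C(1+\|\nabla v\|^2)$, the set of limit points of $\langle\Phi\rangle_T$ as $T\to\infty$ is*
$$\{s\Phi(u_+)+(1-s)\Phi(u_-):\ s_0\le s\le s_1\}.$$
2. *$\|u_+\|\ne\|u_-\|$ and $\|\nabla u_+\|\ne\|\nabla u_-\|$.*

*In particular, none of these solutions has a mean kinetic energy or a mean dissipation rate. For each of them, every measure $s\delta_{u_+}+(1-s)\delta_{u_-}$ with $s_0\le s\le s_1$ arises from some generalized limit.*

Thus "almost every" in [FRT15] cannot be replaced by "every", by "a dense set of data", or by "almost every with respect to a measure of full support in $H$". This holds even if one may select the weak solution. The force is specially constructed, and we make no claim about generic forces.

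On the positive side, the theorem of [FRT15] extends to all these observables simultaneously. Put $\mathcal E(v)=1+\|\nabla v\|^2+\|Av\|^{2/3}$.

**Theorem 2 (convergence almost everywhere).** *Let $f\in H$. Call a Leray–Hopf solution $u$ typical if there is a probability measure $\mu_u$ on $D(A)$ such that*
$$\langle\Phi\rangle_T\to\int\Phi\,d\mu_u\in\mathbb R$$
*for every continuous $\Phi:D(A)\to\mathbb R$ with $\Phi/\mathcal E$ bounded. Then the non-typical solutions form a null set for every invariant Vishik–Fursikov measure.*

Theorem 2 follows quickly from standard tools. Most of the paper is devoted to the next result, from which we derive Theorem 1.

**Theorem 3 (realization).** *Let $X_\mu(y)=X^{(2)}(y)+M_\mu y+c_\mu$ be vector fields on $\mathbb R^d$. Here $X^{(2)}$ is homogeneous quadratic, and $M_\mu,c_\mu$ are affine in a finite-dimensional parameter $|\mu|\le1$. Let $K\subset\mathbb R^d$ be an open ball and let $k\ge1$.*

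*For every $\eta>0$ there are a number $\delta>0$, forces $f_\mu\in C_c^\infty(\mathcal B;\mathbb R^3)$, $C^k$ embeddings $\Theta_\mu:K\to V$, and vector fields $\widetilde X_\mu$ that are $\eta$-close to $X_\mu$ in $C^k$, jointly in $(y,\mu)$, such that:*

* *(a) If $\dot y=\delta\widetilde X_\mu(y)$ in $K$, then $\Theta_\mu(y(t))$ solves (1) with force $f_\mu$.*
* *(b) Let $\mathcal W\subset K$ be open and forward invariant under $\widetilde X_\mu$. Then $\Theta_\mu(\mathcal W)$ has a neighbourhood in $V$ from which every solution is global and strong, and converges exponentially in $V$ to a solution lying in $\Theta_\mu(\mathcal W)$.*
* *(c) If $y-y'\neq0$ lies in a certain open cone around $e_1$, independent of $\eta$, then $\Theta_\mu(y)$ and $\Theta_\mu(y')$ have different energies and different dissipation rates.*

### Method

We construct a steady flow whose linearization has a large, controllable kernel and is otherwise stable. We first do this for a model with finitely many point interactions, in the spirit of [AGHH] (§5). We then replace the points by thin plates (§6). Next we produce the plates by homogenizing a rapidly oscillating flow (§7). This step uses a steady version of the anisotropic kinetic alpha effect of Frisch, She and Sulem [FSS].

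The passage from a large quadratic system to a prescribed smaller one (§8) follows an idea in [V1]. Finally, we realize Bowen's attracting heteroclinic cycle [Ta] (§9).

## 2. Proof of Theorem 2

The energy inequality and the estimate of Foias, Guillopé and Temam ([FGT]; see also [FRT19, §2.1]) give
$$\int_0^1\mathcal E(u(t))\,dt\le C(1+\|u(0)\|^2).$$
An invariant measure $\rho$ is carried by solutions that are uniformly bounded in $H$ [FRT19, §5]. By invariance, $\int\mathcal E(u(0))\,d\rho<\infty$. In particular $u(0)\in D(A)$ almost surely.

Let $\mu_u$ be the regular conditional law of $u(0)$ given the translation-invariant $\sigma$-algebra. Choose countably many bounded continuous functions $g_j$, including $1$, that determine weak convergence of finite measures on the Polish space $D(A)$. By Birkhoff's theorem, for almost every $u$,
$$\langle g_j\mathcal E\rangle_T\to\int g_j\mathcal E\,d\mu_u\quad\text{for all }j,\qquad \int\mathcal E\,d\mu_u<\infty .$$
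For such $u$, the measures $T^{-1}\int_0^T\mathcal E(u(t))\delta_{u(t)}\,dt$ converge weakly to $\mathcal E\mu_u$. Testing with $\Phi/\mathcal E$ proves the theorem. ∎

## 3. The linear problem

From now on $\nu=1$. The general case follows by replacing $u(t)$ with $\nu u(\nu t)$ and $f$ with $\nu^2f$. We centre $\mathcal B$ at the origin. Spaces are complexified, pairings $\langle\cdot,\cdot\rangle$ are bilinear, and a superscript $t$ denotes the transpose. We write $x=(x',x_3)$ and $\Pi=\{\operatorname{Re}z\ge0\}$.

For a divergence-free $U\in C_c^\infty(\mathcal B)$, the linearized operator and its transpose are
$$L_Uv=Av+B(U,v)+B(v,U),\qquad L_U^t\psi=A\psi-P[(\mathcal S\psi)U],$$
where $\mathcal S\psi=\nabla\psi+(\nabla\psi)^T$.

A *pencil* is a family of bounded operators $\mathcal D(z,\lambda)$ between Hilbert spaces, defined for $z\in\Pi\cup\{|z|<z_0\}$ and for $\lambda$ in a complex neighbourhood of a point $\lambda^*\in\mathbb R^{n^2}$. We require it to be continuous, real for real arguments, holomorphic for $|z|<z_0$, and Lipschitz in $\lambda$ uniformly in $z$.

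A pencil is *critical at $\lambda^*$* if the following three conditions hold.

* **(C1)** For each $r>0$, the inverse $\mathcal D(z,\lambda^*)^{-1}$ exists and is uniformly bounded on $\Pi\cap\{|z|\ge r\}$.
* **(C2)** $\mathcal D(0,\lambda^*)$ is Fredholm, and both its kernel and the kernel of its transpose have dimension $n$. Choose real bases $\omega^i$ and $\sigma^j$ of these kernels, called the *right* and *left null vectors*.
* **(C3)** At $(0,\lambda^*)$, the matrix $E_{ij}=\langle\sigma^j,\partial_z\mathcal D\,\omega^i\rangle$ is invertible, and the map $\dot\lambda\mapsto\big(\langle\sigma^j,(\dot\lambda\cdot\partial_\lambda\mathcal D)\omega^i\rangle\big)_{ij}$ is a bijection onto the $n\times n$ matrices.

**Lemma 4.** *Let $\mathcal D$ be critical at $\lambda^*$. Let $\mathcal D'$ be a pencil with the same domain and with $\sup\|\mathcal D'-\mathcal D\|\le\eta$. If $\eta$ is small, then $\mathcal D'$ is critical at a real point $\lambda'=\lambda^*+O(\eta)$. Its null vectors and its matrix $E$ can be chosen within $O(\eta)$ of those of $\mathcal D$.*

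*Proof.* Near $(0,\lambda^*)$, the block of $\mathcal D$ from a complement of the kernel to the range of $\mathcal D(0,\lambda^*)$ is invertible. Let $\Sigma$ and $\Sigma'$ be the corresponding $n\times n$ Schur complements of $\mathcal D$ and $\mathcal D'$. Then $\Sigma(0,\lambda^*)=0$, and (C3) says that $\partial_z\Sigma$ and $\partial_\lambda\Sigma$ are invertible there.

By Cauchy's estimates, $\Sigma'-\Sigma=O(\eta)$ locally in $C^2$. The implicit function theorem gives a real $\lambda'=\lambda^*+O(\eta)$ with $\Sigma'(0,\lambda')=0$. This yields (C2) and (C3), and block elimination gives the null vectors. Moreover,
$$\Sigma'(z,\lambda')=z\big(\partial_z\Sigma(0,\lambda^*)+O(\eta+|z|)\big)$$
is invertible for $0<|z|\le r$, with $r$ independent of $\eta$. For $|z|\ge r$, use (C1) for $\mathcal D$ and a Neumann series. ∎

Fix $d$ and put $n=d(d+1)$. Call a homogeneous quadratic map $Q:\mathbb R^n\to\mathbb R^n$ *rich* if there is a linear map $\iota:\mathbb R^d\to\mathbb R^n$ such that the components of $\iota x+Q(\iota x)$ span the polynomials in $x$ of degree at most two without constant term.

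This condition is open in $(Q,\iota)$, and it is unaffected by multiplying $Q$ by a nonzero scalar. The map $(\xi_1^2,\dots,\xi_n^2)$ is rich: take the components of $\iota x$ to be $\pm(x_i+x_j)$, $i\le j$.

For pencils from $D(A)$ to $H$, we denote the right and left null vectors by $\psi^i$ and $\phi^j$. We put $\phi_\xi=\sum\xi_j\phi^j$ and
$$b(\phi,\psi)=\int_\Omega\sum_{j,l}\phi_j\phi_l\,\partial_l\psi_j=-\langle B(\phi,\phi),\psi\rangle,\qquad Q(\xi)=E^{-1}\big(b(\phi_\xi,\psi^i)\big)_i. \tag{2}$$

**Proposition 5.** *There is an affine family $U(\lambda)$ of divergence-free fields in $C_c^\infty(\mathcal B)$ such that $L^t_{U(\lambda)}+z$ is critical at some $\lambda^*$, the map $Q$ is rich, and*
$$\langle U(\lambda^*),\phi^1\rangle\ne0,\qquad\langle AU(\lambda^*),\phi^1\rangle\ne0 .$$

We prove this in §§4–7. By the Navier–Stokes scaling, it suffices to prove it for one dilate $(\ell\Omega,\ell\mathcal B)$.

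## 4. The Green function

For $z=\kappa^2$ put
$$F_z(x)=\frac{1-e^{-\kappa|x|}}{4\pi z|x|},\qquad G_z=\operatorname{curl}\operatorname{curl}(F_ze_3),\qquad k_z=\partial_3(G_z)_3 .$$
On $\Pi$ we use the principal square root. Since $(z-\Delta)F_z=1/(4\pi|x|)$, the field $(z-\Delta)G_z$ equals $\delta_0e_3$ plus a gradient.

For $x\ne0$, $\nabla F_z$ is entire in $\kappa$. The term of $F_z$ linear in $\kappa$ is $\kappa|x|^2/(24\pi)$, so $k_z$ has no term linear in $\kappa$. The kernel $k_z$ is odd in $x_3$, and we set $k_z(0)=0$. With $c=x_3/|x|$,
$$k_0(x)=\frac{c(1-3c^2)}{8\pi|x|^2},\qquad \partial_3k_0(x)=\frac{1-12c^2+15c^4}{8\pi|x|^3}. \tag{3}$$

Define $\mathcal G_{z,y}\in H$ by $\langle\mathcal G_{z,y},(A+z)\psi\rangle=\psi_3(y)$ for all $\psi\in D(A)$. Write
$$\mathcal G_{z,y}=G_z(\cdot-y)+R_{z,y},\qquad \Gamma(z;x,y)=\partial_{x_3}(\mathcal G_{z,y})_3(x)=k_z(x-y)+r(z;x,y).$$

**Lemma 6.**

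* *(a) The map $y\mapsto R_{0,y}$ is smooth from $\mathcal B$ to $H^2(\Omega)$.*
* *(b) For $z\in\Pi$, in each $C^j(\mathcal B\times\mathcal B)$,*
$$r(z)=O\big((1+|z|)^{-1}\big),\qquad r(z)-r(0)=O(|z|).$$
*The same estimates hold for $k_z$ on compact subsets of $\mathbb R^3\setminus\{0\}$.*
* *(c) Near $z=0$, the kernel $\Gamma$ is smooth in $(x,y)$ and holomorphic in $z$, both on $\{x\neq y\}$ and when restricted to $\{x_3=y_3\}$.*
* *(d) The regular part for $\ell\Omega$ is $\ell^{-2}r(\ell^2z;x/\ell,y/\ell)$.*

*Proof.* We let $y$ range over a slightly larger ball, and take $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near its closure. Set
$$w_y=\operatorname{curl}\big[(1-\zeta)\operatorname{curl}(F_z(\cdot-y)e_3)\big].$$
This field is smooth and divergence-free, and it equals $G_z(\cdot-y)$ near $\partial\Omega$. Therefore
$$R_{z,y}=-w_y+(A+z)^{-1}P(z-\Delta)w_y ,$$
which proves (a).

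On $\Pi$ we have $\operatorname{Re}\kappa\ge|\kappa|/\sqrt2$, so $w_y$ and all its derivatives are $O((1+|z|)^{-1})$. Hence all $y$-derivatives of $R_{z,y}$ obey this bound in $L^2(\Omega)$. The function $(R_{z,y})_3(x)$ is symmetric in $x$ and $y$, so its pure $x$-derivatives obey the bound too. Interior Sobolev estimates give the first assertion of (b).

The same argument shows that $r$ is holomorphic in $\kappa$ near $0$, with values in $C^j$. Off the diagonal, $\Gamma$ depends only on $\kappa^2$. Thus $r=\Gamma-k_z$ has no term linear in $\kappa$, and it is even in $\kappa$ when $x_3=y_3$. This proves the second estimate in (b), and (c). The assertions about $k_z$ follow from its formula, and (d) is scaling. ∎

We also need $k_z$ on the vertical axis. Let $\mathsf p_s$ be the heat kernel. From
$$F_z=\int_0^\infty e^{-zt}\int_t^\infty \mathsf p_s\,ds\,dt,\qquad (G_z)_3=-(\partial_1^2+\partial_2^2)F_z,$$
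we obtain, for $h>0$,
$$k_z(\pm he_3)=\mp\frac{\gamma(h^2z)}{4\pi h^2},\qquad \gamma(z)=2\pi\int_0^\infty e^{-zt}\int_t^\infty s^{-2}\mathsf p_s(e_3)\,ds\,dt. \tag{4}$$
The function $\gamma$ is the Laplace transform of a positive probability density with mean $1/4$. So $|\gamma|<1$ on $\Pi\setminus\{0\}$, $\gamma\to0$ at infinity, and $\gamma(z)=1-z/4+o(z)$. Consequently, for some $c_0>0$,
$$|1+\gamma(z)|\ge c_0,\qquad |1-\gamma(z)|\ge c_0\min(1,|z|)\qquad(z\in\Pi). \tag{5}$$

## 5. A point model

Given distinct *nodes* $y^\alpha\in\mathcal B$ and *gains* $\Lambda=\operatorname{diag}(\lambda_\alpha)$, consider the matrix pencil
$$\mathcal D=I+\mathsf T(z)\Lambda,\qquad \mathsf T(z)_{\alpha\beta}=\Gamma(z;y^\alpha,y^\beta). \tag{6}$$
The gains of $n^2$ *control nodes* form the parameter $\lambda$. The other gains are fixed real numbers.

**Lemma 7.** *After a dilation of $(\Omega,\mathcal B)$, the nodes and gains can be chosen so that (6) is critical, $\sum_\alpha\sigma^1_\alpha\ne0$, and the map*
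$$\xi\mapsto E^{-1}\Big(\sum_\alpha\omega^i_\alpha\Big(\sum_j\xi_j\sigma^j_\alpha\Big)^2\Big)_i \tag{7}$$
*is rich.*

*Proof.* **Geometry.** Take distinct points $p_1,\dots,p_n$ on a line whose direction satisfies $1-12c^2+15c^4=0$, for example $c^2=(6+\sqrt{21})/15$. By (3),
$$\partial_3k_0(p_i-p_j)=0,\qquad k_0(p_i-p_j)\ne0\qquad(i\ne j). \tag{8}$$

We claim that the $n^2$ functions
$$f_{ij}(y)=k_0(p_i-y)\,(\partial_3k_0)(y-p_j)$$
are linearly independent. Each $f_{ij}$ is a rational function times $|y-p_i||y-p_j|$. The polynomials $|y-p_i|^2$ are distinct irreducibles, so the square roots of their distinct square-free products are linearly independent over $\mathbb R(y)$.

A relation $\sum c_{ij}f_{ij}=0$ therefore splits into $\sum c_{ii}f_{ii}=0$ and $c_{ij}f_{ij}+c_{ji}f_{ji}=0$ for $i\ne j$. The function $f_{ii}$ is singular exactly at $p_i$, so $c_{ii}=0$. At $p_j$, the function $f_{ij}$ has a singularity of order three by (8), while $f_{ji}$ has one of order at most two. So $c_{ij}=0$, which proves the claim.

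We can thus choose control nodes $y^1,\dots,y^{n^2}$, different from the $p_i$, for which the $n^2\times n^2$ matrix $(f_{ij}(y^q))$ is invertible. The remaining nodes form $n$ pairs:
$$p_i^\pm=p_i\pm\tfrac h2e_3,\qquad\text{with gains }\mp4\pi h^2 .$$
We will choose the dilation factor $\ell$ large, and then $h$ small.

**Eliminating the control nodes.** Let a subscript $c$ denote the control block. By Lemma 6, there is $\lambda_0>0$ such that $\|\mathsf T_{cc}(z)\Lambda_c\|\le1/2$ for $|\lambda|\le\lambda_0$, all $z\in\Pi$ and all large $\ell$. For $x$ near $p_i$ and $y$ near $p_j$, define the smooth function
$$\mathcal K_{ij}(x,y)=r(z;x,y)+(1-\delta_{ij})k_z(x-y)-\sum_{q,q'}\Gamma(z;x,y^q)\big[\Lambda_c(I+\mathsf T_{cc}\Lambda_c)^{-1}\big]_{qq'}\Gamma(z;y^{q'},y).$$
Put $\mathcal N_{ij}(z,\lambda)=\partial_{y_3}\mathcal K_{ij}(p_i,p_j)$.

As $\ell\to\infty$, the regular part $r$ tends to zero. By (8), $\mathcal N_{ij}(0,\lambda)$ converges uniformly to a holomorphic function of the form
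$$\sum_q\lambda_qf_{ij}(y^q)+O(|\lambda|^2).$$
Hence, for large $\ell$, the map $\mathcal N(0,\cdot)$ has a nondegenerate real zero, which tends to $0$ as $\ell\to\infty$.

For fixed $\ell$, we measure errors in the algebra norm
$$\sup|F(z,\lambda)|+\sup\frac{|F(z,\lambda)-F(0,\lambda)|}{|z|}\qquad(z\in\Pi,\ |\lambda|\le\lambda_0).$$
By Lemma 6(b), $\mathcal K_{ij}$ and its spatial derivatives are bounded in this norm.

By (4), the Schur complement of the control block is the sum of two matrices. The first is block diagonal, with blocks $\begin{pmatrix}1&-\gamma\\-\gamma&1\end{pmatrix}$, where $\gamma=\gamma(h^2z)$. The second is the matrix of the values of $\mathcal K_{ij}$ at the paired nodes, multiplied on the right by their gains. In the basis of even vectors $(1,1)$ and odd vectors $(1,-1)$, the sum is
$$\begin{pmatrix}(1-\gamma)I-4\pi h^3\mathcal N+O(h^4)&O(h^2)\\ O(h^3)&(1+\gamma)I+O(h^2)\end{pmatrix}.$$
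The odd block is invertible by (5). Eliminating it leaves
$$\Sigma(z,\lambda)=(1-\gamma(h^2z))I-4\pi h^3\mathcal N_h(z,\lambda),\qquad\mathcal N_h=\mathcal N+O(h).$$

**Criticality.** For small $h$, the map $\mathcal N_h(0,\cdot)$ has a nondegenerate real zero $\lambda^*$ near that of $\mathcal N(0,\cdot)$. On $\Pi$ we then have
$$|\mathcal N_h(z,\lambda^*)|\le C\min(1,|z|),\qquad |1-\gamma(h^2z)|\ge c_0h^2\min(1,|z|).$$
So, for small $h$, the matrix $\Sigma(z,\lambda^*)$ is invertible on $\Pi\setminus\{0\}$. Since $\mathsf T(z)\to0$ at infinity, (C1) follows. At $(0,\lambda^*)$ we have $\Sigma=0$ and $\partial_z\Sigma=\frac{h^2}4(I+O(h))$, and $\partial_\lambda\Sigma$ is bijective. This gives (C2) and (C3).

**Null vectors.** By back substitution, we may take $\omega^i$ and $\sigma^i$ equal to $\delta_{ij}(1,1)+O(h)$ on the $j$-th pair. Then $E=\frac{h^2}2(I+O(h))$. On the control nodes, $\omega^i=O(h^2)$ and $|\sigma^i|\le C|\lambda^*|$, with $C$ independent of large $\ell$.

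Thus $\sum_\alpha\sigma^1_\alpha$ is close to $2$ if $\ell$ is large and $h$ is small. Up to a nonzero factor, (7) equals $(\xi_1^2,\dots,\xi_n^2)+O(h)|\xi|^2$, so it is rich. ∎

## 6. From points to a differential operator

For $a\in C_c^\infty(\mathcal B)$ define
$$\mathcal L_a\psi=A\psi+P(a\,\partial_3\psi_3\,e_3).$$

**Lemma 8.** *There is an affine family $a_\lambda\in C_c^\infty(\mathcal B)$ such that $\mathcal L_{a_\lambda}+z$ is critical at some $\lambda^*$. Its left null vectors lie in $V$, its map $Q$ is rich, and $\int a_{\lambda^*}\phi^1_3\ne0$.*

*Proof.* Let $\mathbb D$ be the unit disc. Choose probability densities $\theta\in C_c^\infty(\mathbb D)$, radial, and $\vartheta\in C_c^\infty((1,2))$. Take one copy of $\mathbb D\times(1,2)$ for each node, with the measure $d\mathsf m=\theta(x')\vartheta(s)\,dx'ds$. Let $\mathcal X=L^2(\mathsf m)$ on their disjoint union. On the copy with index $\alpha$, put
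$$\mathsf y(x',s)=y^\alpha+(\varepsilon x',e^{-ms}),\qquad m\le\infty .$$
Let $\mathsf T^{\varepsilon,m}(z)$ be the operator on $\mathcal X$ with kernel $\Gamma(z;\mathsf y(\cdot),\mathsf y(\cdot))$, and consider the pencil $I+\mathsf T^{\varepsilon,m}\Lambda$.

For $(\varepsilon,m)=(0,\infty)$, this pencil is the direct sum of (6) and an identity operator, so it is critical. To right and left null vectors $\omega,\sigma$ we associate the fields
$$\psi=-\int\mathcal G_{0,\mathsf y}\,\Lambda\omega\,d\mathsf m,\qquad \phi=-\int\partial_{y_3}\mathcal G_{0,\mathsf y}\,\sigma\,d\mathsf m. \tag{9}$$

We need one estimate for single-layer potentials. If $g\in H^2(\mathbb R^2)$ is supported in $\mathbb D$, then $Z[g]=G_0*(g\,\delta_{\{x_3=0\}})$ satisfies
$$|\nabla Z[g](x)|\le C\|g\|_{H^2}(1+|x|)^{-2}. \tag{10}$$
The decay is clear from the kernel. For boundedness, write $\varrho=|\xi'|$. The Fourier transform of $G_0$ in $x'$ is
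$$\frac{e^{-\varrho|x_3|}}{4\varrho}\big(-i\xi'x_3,\ 1+\varrho|x_3|\big).$$
Hence the transform of $\nabla G_0$ is bounded, and $\|\hat g\|_{L^1}\le C\|g\|_{H^2}$ completes the estimate.

**Step 1: flat discs ($m=\infty$, $\varepsilon\to0$).** The kernel $k_z$ vanishes between points of the same horizontal disc. By Lemma 6, $\mathsf T^{\varepsilon,\infty}$ therefore has a smooth kernel, which converges smoothly, and uniformly in $z$, to that of $\mathsf T^{0,\infty}$. Lemma 4 gives criticality for small $\varepsilon$.

The equations $\omega=-\mathsf T\Lambda\omega$ and $\sigma=-\Lambda\mathsf T^t\sigma$ show that the null vectors do not depend on $s$. They also show that these converge in $C^2$ to null vectors $(\omega_\alpha)$, $(\sigma_\alpha)$ of the point model. We claim that
$$\varepsilon\,b(\phi,\psi)\longrightarrow-3c_1\sum_\alpha\omega_\alpha\sigma_\alpha^2,\qquad c_1=\int_{\mathbb R^3}(\partial_3Z_1)^2>0,\quad Z=Z[\theta]. \tag{11}$$

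Fix small disjoint balls centred at the nodes. The region outside them contributes $O(1)$ to $b$, by Lemma 6(a). In the ball around $y^\alpha$, write $\phi=\phi^s+\phi^r$ and $\psi=\psi^s+\psi^r$, where the superscript $s$ denotes the free-space field of that disc. In the variable $X=(x-y^\alpha)/\varepsilon$, (10) gives
$$\varepsilon^2\phi^s=\sigma_\alpha\partial_3Z(X)+\frac{o(1)}{(1+|X|)^2},\qquad \varepsilon^2\nabla\psi^s=-\lambda_\alpha\omega_\alpha\nabla Z(X)+\frac{o(1)}{(1+|X|)^2}.$$
The remainders are divergence-free. They converge in $C^1$ on the ball, by Lemma 6(a) and interior regularity for the Stokes system. The null-vector equations for (6) say exactly that their limits satisfy
$$\partial_3\psi^r_3(y^\alpha)=\omega_\alpha,\qquad\lambda_\alpha\phi_3^r(y^\alpha)=\sigma_\alpha .$$

Now expand $b$. Terms with at most one singular factor are $O(1)$.

The term with three singular factors is exactly zero. Indeed, under reflection in the plane of the disc, $\psi^s_3,\phi^s_1,\phi^s_2$ are even and $\psi^s_1,\psi^s_2,\phi_3^s$ are odd, so the integrand is odd.

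By axial symmetry, $\int\partial_3Z\otimes\partial_3Z=\operatorname{diag}(c_1,c_1,c_3)$ for some $c_3$. Since $\operatorname{div}\psi^r=0$, the term containing $\phi^s,\phi^s,\psi^r$, multiplied by $\varepsilon$, tends to $(c_3-c_1)\omega_\alpha\sigma_\alpha^2$.

The terms containing $\phi^s,\phi^r,\psi^s$, multiplied by $\varepsilon$, tend to
$$-\sigma_\alpha\omega_\alpha\sum_{j,l}\lambda_\alpha\phi^r_l(y^\alpha)\int\partial_3Z_j(\partial_lZ_j+\partial_jZ_l)=-(2c_1+c_3)\,\omega_\alpha\sigma_\alpha^2 .$$
Here we used $\operatorname{div}Z=0$ and axial symmetry. Adding the contributions proves (11).

Fix $\varepsilon$ so small that $\int\sigma^1d\mathsf m\ne0$ and the map defined by (2) and (9) is rich.

**Step 2: thickening ($m\to\infty$).** The operator $\mathsf T^{\varepsilon,m}$ is the sum of the self-interactions of the plates through $k_z$ and a part with smooth kernel. The smooth part converges to $\mathsf T^{\varepsilon,\infty}$ uniformly on $\Pi$. We show that the self-interactions tend to zero in norm. This is the purpose of the exponential profile $e^{-ms}$.

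Let $z\in\Pi$ and $\beta=\sqrt{\varrho^2+z}$. Then $\operatorname{Re}\beta\ge\varrho$ and $z=(\beta-\varrho)(\beta+\varrho)$. The Fourier transform of $k_z$ in $x'$ therefore satisfies
$$|\hat k_z(\xi',x_3)|=\Big|\frac{\varrho^2}{2z}\big(e^{-\beta|x_3|}-e^{-\varrho|x_3|}\big)\Big|\le\tfrac14\varrho|x_3|e^{-\varrho|x_3|}.$$
It follows that, uniformly in $\xi'$ and $z$,
$$\iint|\hat k_z(\xi',e^{-ms}-e^{-mt})|^2\,\vartheta(s)\vartheta(t)\,ds\,dt\le C/m. \tag{12}$$
To see this, note that the strip $|s-t|\le1/m$ contributes $O(1/m)$. If $t>s+1/m$, then $|\hat k_z|^2\le v^2e^{-v}$, where $v=\varrho e^{-ms}$ and $|ds|=|dv|/(mv)$. The remaining region is symmetric.

By Plancherel's theorem in $x'$ and the Hilbert–Schmidt bound (12), the self-interactions have norm $O(m^{-1/2})$ on $\mathcal X$. Convolution commutes with $\nabla_{x'}$, so the same holds on $L^2(\vartheta\,ds;H^2(\mathbb D))$. Thus $\mathsf T^{\varepsilon,m}\to\mathsf T^{\varepsilon,\infty}$ uniformly on $\Pi$.

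To treat a full neighbourhood of $z=0$, put $\tau_0v=v_3\circ\mathsf y$ and $\tau_1v=(\partial_3v_3)\circ\mathsf y$. By the trace theorem on horizontal planes, both map $D(A)$ to $\mathcal X$ with norms bounded independently of $m$. For finite $m$,
$$\mathsf T^{\varepsilon,m}(z)=\tau_1(A+z)^{-1}\tau_0^t=\mathsf T^{\varepsilon,m}(0)-z\,(\tau_1A^{-1})\big(\tau_0(A+z)^{-1}\big)^t .$$
These operators are holomorphic and uniformly bounded on a fixed disc around $0$. Vitali's theorem extends the norm convergence to a smaller disc. By Lemma 4, the pencil is critical for large $m$, and its null vectors and matrix $E$ converge.

The null vectors are bounded in $L^2(\vartheta\,ds;H^2(\mathbb D))$. Indeed, in the null-vector equations we can move the smooth part to the right-hand side and absorb the small self-interactions by a Neumann series. By (10) and Lemma 6(a), the fields $\phi$ and $\nabla\psi$ are then bounded in $L^6(\Omega)$. They converge pointwise off the discs, and hence in $L^3$. So $b(\phi,\psi)$ converges.

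Fix a large finite $m$ for which richness and $\int\sigma^1d\mathsf m\ne0$ still hold.

**Step 3: the operator.** Let $a_\lambda$ be the density of the push-forward of $\Lambda\mathsf m$ under $\mathsf y$. It belongs to $C_c^\infty(\mathcal B)$, it is affine in $\lambda$, and
$$\mathcal L_{a_\lambda}=A+\tau_0^t\Lambda\tau_1 .$$
Condition (C1) for $\mathcal L_{a_\lambda}+z$ follows from the identity
$$(\mathcal L_a+z)^{-1}=(A+z)^{-1}-(A+z)^{-1}\tau_0^t\Lambda(I+\mathsf T\Lambda)^{-1}\tau_1(A+z)^{-1}.$$
The operator $\mathcal L_a:D(A)\to H$ is a compact perturbation of $A$. Its right and left null vectors are exactly the fields (9), with $\omega=\tau_1\psi$ and $\sigma=\Lambda\tau_0\phi$. Direct differentiation gives
$$\langle\sigma,\partial_z(\mathsf T\Lambda)\omega\rangle=-\langle\phi,\psi\rangle,\qquad \langle\sigma,\partial_\lambda(\mathsf T\Lambda)\omega\rangle=-\langle\phi,\partial_\lambda\mathcal L_{a_\lambda}\psi\rangle .$$
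So (C2), (C3) and richness carry over.

Finally, $\int a\phi_3=\int\sigma\,d\mathsf m$. The identity $\langle\phi,Av\rangle=-\int a\phi_3\,\partial_3v_3$ for $v\in D(A)$ shows that $\phi\in V$. ∎

## 7. Homogenization: proof of Proposition 5

Let $a=a_\lambda$ be given by Lemma 8. Choose $\zeta\in C_c^\infty(\mathcal B)$ equal to $1$ on the supports of all $a_\lambda$. For $y\in(\mathbb R/2\pi\mathbb Z)^3$, put $W(x,y)=W^{(1)}+W^{(2)}$, where
$$\begin{aligned}W^{(1)}&=4\zeta(x)\cos y_2\cos y_3\,e_1-a(x)\cos2y_2\,e_3,\\ W^{(2)}&=4\zeta(x)\cos y_1\cos y_3\,e_2-a(x)\cos2y_1\,e_3 .\end{aligned}$$
These fields are divergence-free in $y$ and have mean zero.

### The cell problem

A bar denotes the mean over $y$. Let $\mathcal RF=(-\Delta_y)^{-1}P_y(F-\overline F)$, where $P_y$ is the periodic Leray projection. For a symmetric matrix $S$, define
$$\chi_1=\mathcal R(SW),\qquad\chi_2=\mathcal R\big((\mathcal S_y\chi_1)W\big),\qquad\chi_3=\mathcal R\big((\mathcal S_y\chi_2)W\big).$$
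We claim that
$$\overline{(\mathcal S_y\chi_1)W}=0,\qquad \mathcal A(S):=\overline{(\mathcal S_y\chi_2)W}=\tfrac12a\,(S_{11}+S_{22})\,e_3. \tag{13}$$

Put $\beta_l=\partial_{y_l}(-\Delta_y)^{-1}W$. Integration by parts shows that the $l$-th component of $\overline{(\mathcal S_y\mathcal RF)W}$ is $-\overline{\beta_l\cdot F}$. For $F=SW$ this vanishes, because $S\partial_{y_l}(-\Delta_y)^{-1}$ is skew-symmetric. For $F=(\mathcal S_y\chi_1)W$, a second integration by parts gives
$$\mathcal A(S)_l=\overline{\chi_1\cdot(W\cdot\nabla_y\beta_l+\beta_l\cdot\nabla_yW)} .$$

This expression is cubic in $W$. Every frequency of $W^{(1)}$ has zero first coordinate and nonzero second coordinate, and the reverse holds for $W^{(2)}$. No mixed triple of frequencies sums to zero, so the two fields contribute separately.

For $W=W^{(1)}=W_1e_1+W_3e_3$, we have
$$W\cdot\nabla_y\beta_l+\beta_l\cdot\nabla_yW=\big(\tfrac12W_3\,\partial_3\partial_lW_1+\tfrac14\partial_lW_3\,\partial_3W_1\big)e_1,$$
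$$(\chi_1)_1=\tfrac12S_{11}W_1+\tfrac14S_{13}W_3 .$$
For $l=1,2$, the product has zero mean in $y_3$. For $l=3$, its mean is $-\frac14S_{11}\overline{W_3W_1^2}=\frac12aS_{11}$. The field $W^{(2)}$ likewise contributes $\frac12aS_{22}$. This proves (13).

### The oscillating flow

If $F(x,y)$ is divergence-free and of mean zero in $y$, set
$$[F](x)=N^{-1}\operatorname{curl}\Big(\big(\operatorname{curl}_y(-\Delta_y)^{-1}F\big)(x,Nx)\Big).$$
This field is divergence-free. It equals $F(x,Nx)$ plus $N^{-1}$ times an expression containing one derivative in the slow variable $x$. Define
$$U(\lambda)=N^{2/3}[W],\qquad \Xi[S]=\sum_{j=1}^3N^{-1-j/3}[\chi_j],$$
where $S$ may now depend on $x$. Both fields are supported in $\operatorname{supp}\zeta$, and $U$ is affine in $\lambda$. All estimates below are uniform for bounded complex $\lambda$.

Suppose that, in $L^2(\operatorname{supp}\zeta)$,
$$\|S\|\le1,\qquad\|\nabla^jS\|\le N^{j-1}\quad(1\le j\le3). \tag{14}$$
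Then, with the error measured in $L^2$,
$$L_U^t\,\Xi[S]=P\big(SU-\mathcal A(S)\big)+O(N^{-1/3}). \tag{15}$$

To prove this, expand $-\Delta\Xi-(\mathcal S\Xi)U$. The terms in which every derivative falls on the fast variable are
$$\sum_{j=1}^3\Big(N^{1-j/3}(-\Delta_y\chi_j)-N^{2/3-j/3}(\mathcal S_y\chi_j)W\Big).$$
By the cell equations and (13), this sum telescopes, modulo $y$-gradients, to
$$N^{2/3}SW-\mathcal A(S)-N^{-1/3}(\mathcal S_y\chi_3)W .$$
In every other term, $j\ge1$ factors of $N$ are replaced by $j$ slow derivatives. By (14), these cost at most $CN^{j-1}$, so the term is $O(N^{2/3-1})$. Similarly, each $y$-gradient differs from a true gradient by $O(N^{-1/3})$, and $P$ annihilates true gradients. Since $U=N^{2/3}W(x,Nx)+O(N^{-1/3})$ uniformly, (15) follows.

### Conjugation

For $\psi\in H$, let $\psi^\flat$ be its mollification at scale $1/N$, and put
$$J\psi=\psi+\Xi[\mathcal S\psi^\flat].$$
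The standard estimates for mollifiers give
$$\|(J-I)\psi\|\le CN^{-1/3}\|\psi\|,\qquad\|\nabla(J-I)\psi\|_{L^6}\le CN^{-1/3}\|\psi\|_{H^2}. \tag{16}$$
Also, $J-I$ maps $H$ boundedly into $D(A)$. Hence, for large $N$, $J$ is an automorphism of both $H$ and $D(A)$.

Let $\|\psi\|_{H^2}\le1$. Then $S=\mathcal S\psi^\flat$ satisfies (14) up to a constant, and $\|S-\mathcal S\psi\|\le C/N$ on $\operatorname{supp}\zeta$. Since $\operatorname{div}\psi=0$, formula (13) gives $\mathcal A(\mathcal S\psi)=-a\,\partial_3\psi_3\,e_3$. Adding $L_U^t\psi$ to (15), we get $L_U^tJ\psi=\mathcal L_a\psi+O(N^{-1/3})$. Together with (16), this yields
$$\|J^{-1}L_U^tJ-\mathcal L_a\|_{D(A)\to H}\le CN^{-1/3}.$$

By Lemma 4, the pencil $J^{-1}L_U^tJ+z$ is critical at some $\lambda_N\to\lambda^*$. Hence so is $L_U^t+z$. By Lemma 4 and (16), its matrix $E$ converges, and its null vectors satisfy
$$\|\nabla(\psi_N-\psi)\|_{L^6}+\|\phi_N-\phi\|\le CN^{-1/3}.$$

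Testing $L_U\phi_N=0$ with $\phi_N$ gives $\|\nabla\phi_N\|\le\|U\|_\infty\|\phi_N\|\le CN^{2/3}$. Therefore
$$\|\phi_N-\phi\|_{L^{12/5}}\le\|\phi_N-\phi\|^{3/4}\|\phi_N-\phi\|_{L^6}^{1/4}\le CN^{-1/12}.$$
By Hölder's inequality, $b(\phi_N,\psi_N)\to b(\phi,\psi)$. So $Q$ is rich for large $N$.

Finally, pair (15), for a constant matrix $S$, with $\phi^1_N$. The left side vanishes, and we obtain
$$\langle SU,\phi_N^1\rangle\to\tfrac12(S_{11}+S_{22})\int a\phi^1_3 .$$
Take $S=I$, and then $S=\operatorname{diag}(2,2,4)$, noting that $-N^{-2}\Delta U=\operatorname{diag}(2,2,4)\,U+O(N^{-1/3})$. It follows that $\langle U,\phi_N^1\rangle$ and $N^{-2}\langle AU,\phi_N^1\rangle$ both have nonzero limits. Fixing a large $N$ proves Proposition 5. ∎

## 8. Proof of Theorem 3

We use the centre manifold theorem in the following standard form [He, §§6.1–6.2], [HI, Chapter 2].

> Let $L=L_U$ have a semisimple eigenvalue $0$, with the rest of its spectrum in $\{\operatorname{Re}z>0\}$. Consider $v_t+Lv=\mathcal F(v,p)$, where $p$ is a finite-dimensional parameter. Assume that $\mathcal F$ is smooth in $(v,p)$ for $v\in V$, takes values in $D(A^{-1/4})$, and satisfies $\mathcal F(0,0)=0$ and $\partial_v\mathcal F(0,0)=0$.
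>
> Then, for any given finite order of smoothness and all small $p$, there is a locally invariant graph in $V$ over a fixed ball in $\ker L$. It is jointly smooth in the base point and $p$ to that order, it is tangent to $\ker L$ at the origin when $p=0$, and it contains all small equilibria.
>
> Moreover, a datum at small distance $e$ from the inner half of the graph has an associated point on the graph within distance $Ce$. If the forward orbit of that point stays in the inner half, then the solution with the given datum is global and stays within $Ce\exp(-ct)$ of that orbit in $V$, for some $c>0$.

The theorem applies to (1) because $B:V\times V\to D(A^{-1/4})$ is bounded.

**Prescribing the linear part.** Take the family of Proposition 5, and put $U^*=U(\lambda^*)$. The operator $L_{U^*}$ is sectorial with compact resolvent. Its zero eigenvalue is semisimple, because $E_{ij}=\langle\phi^j,\psi^i\rangle$ is invertible. Its other eigenvalues have positive real part by (C1).

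For $\lambda$ near $\lambda^*$, factor the Riesz projection for the eigenvalues near $0$ analytically as $\mathcal I_\lambda\mathcal P_\lambda$. Here
$$\mathcal I_\lambda:\mathbb R^n\to D(A),\qquad \mathcal P_\lambda\mathcal I_\lambda=I,\qquad \mathcal I_{\lambda^*}\xi=\phi_\xi .$$
Put
$$\mathcal M(\lambda)=\mathcal P_\lambda L_{U(\lambda)}\mathcal I_\lambda,\qquad Q_\lambda(\xi)=-\mathcal P_\lambda B(\mathcal I_\lambda\xi,\mathcal I_\lambda\xi).$$
Then $Q_{\lambda^*}=Q$. By (C3), $\mathcal M$ is a local diffeomorphism onto a neighbourhood of the zero matrix.

Choose $\iota$ as in the definition of richness. Since that condition is open, we may also arrange that
$$\langle U^*,\phi_{\iota e_1}\rangle\ne0,\qquad\langle AU^*,\phi_{\iota e_1}\rangle\ne0. \tag{17}$$
By richness, there is a linear map $\pi:\mathbb R^n\to\mathbb R^d$ with
$$\pi\iota=I,\qquad\pi Q(\iota x)=X^{(2)}(x).$$
For small $\tau>0$ and small $d\times d$ matrices $M$, define $\lambda=\lambda(\tau,M)$ by
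$$\mathcal M(\lambda)=\tau(I-\iota\pi)-\iota M\pi .$$
Then $\pi\mathcal P_\lambda L_{U(\lambda)}=-M\pi\mathcal P_\lambda$. When $M=0$, the operator $L_{U(\lambda)}$ has a semisimple zero eigenvalue with eigenspace $\mathcal I_\lambda\iota\mathbb R^d$, and its other eigenvalues have positive real part.

**Prescribing the constant part.** The map $\mathcal P_{\lambda^*}$ sends the divergence-free fields in $C_c^\infty(\mathcal B)$ onto $\mathbb R^n$. Otherwise, some nonzero $\psi\in\ker L^t_{U^*}$ would have $\operatorname{curl}\psi=0$ in $\mathcal B$. Since $\operatorname{curl}\psi$ is harmonic outside $\operatorname{supp}U^*\subset\mathcal B$, it would vanish throughout $\Omega$. As $\psi\in V$, this would force $\psi=0$.

We can therefore choose divergence-free $g=g(\lambda,c)\in C_c^\infty(\mathcal B)$, smooth in $\lambda$ and linear in $c\in\mathbb R^d$, with $\pi\mathcal P_\lambda g=c$. Take
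$$f=-\Delta U(\lambda)+U(\lambda)\cdot\nabla U(\lambda)+g .$$
Then $v=u-U(\lambda)$ satisfies $v_t+L_{U(\lambda)}v+B(v,v)=g$. Its coordinate $x=\pi\mathcal P_\lambda v$ satisfies
$$\dot x=Mx+c-\pi\mathcal P_\lambda B(v,v). \tag{18}$$

**Rescaling.** Fix $\tau$, and apply the centre manifold theorem with parameter $(M,c)$ and order $k+2$. Using $x$ as the coordinate, the manifold has the form
$$v=\mathcal I_\lambda\iota x+w(x,M,c),\qquad w(0,M,0)=0,\quad\partial_xw(0,0,0)=0 .$$
Substitute $x=\delta y$, $M=\delta M_\mu$ and $c=\delta^2c_\mu$. Then $w=O(\delta^2)$ in $C^k$ as a function of $(y,\mu)$. Equation (18) becomes $\dot y=\delta\widetilde X_\mu(y)$, where, in $C^k$,
$$\widetilde X_\mu(y)=M_\mu y+c_\mu+\pi Q_{\lambda(\tau,0)}(\iota y)+O_\tau(\delta).$$
Choose first $\tau$ and then $\delta$ small. Then $\widetilde X$ is $\eta$-close to $X$. Setting $\Theta_\mu(y)=U(\lambda)+v$ gives (a), and the attraction property of the centre manifold gives (b).

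With this order of limits, we have in $V$
$$\Theta_\mu(y)+\Theta_\mu(y')=2U^*+o(1),\qquad\Theta_\mu(y)-\Theta_\mu(y')=\delta\big(\phi_{\iota(y-y')}+o(1)|y-y'|\big).$$
Take the inner products of these two expressions in $H$ and in $V$. By (17), this proves (c). ∎

## 9. Proof of Theorem 1

### A quadratic heteroclinic cycle

Consider the planar family $X_\mu$ given by
$$\dot x=1-x^2+xy-3y,\qquad\dot y=y(4x+2y-2)+\mu_1+\mu_2y .$$
Let $\mu=0$. The line $y=0$ is invariant. So is the parabola $F:=1-x^2-y=0$, since $\dot F=2(y-x)F$.

On the line, $\dot x=1-x^2$. On the parabola, $\dot x=y(x-2)$. Hence the segment from $(-1,0)$ to $(1,0)$ and the returning parabolic arc form a heteroclinic cycle. The saddle $(1,0)$ has eigenvalues $-2$ and $2$. The saddle $(-1,0)$ has eigenvalues $-6$ and $2$.

The derivative in $\mu_j$ of the splitting distance of a connection is a nonzero multiple of the Melnikov integral [Ku, Chapter 6]
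$$\int_{\mathbb R}\exp\Big(-\int_0^t\operatorname{div}X_0\Big)\det(X_0,\partial_{\mu_j}X_\mu)\,dt$$
along that connection. On the segment, the determinant is $1-x^2>0$ for $j=1$, and it is $0$ for $j=2$. On the arc, it is $y^2(x-2)<0$ for $j=2$. The two splitting distances therefore have an invertible Jacobian in $\mu$.

Apply Theorem 3 with $d=2$, $k=3$, a ball $K$ containing the cycle, and $\eta$ small. The splitting distances of $\widetilde X_\mu$ are $C^1$-close to those of $X_\mu$. By the implicit function theorem, for some small $\mu$ the field $\widetilde X_\mu$ has a heteroclinic cycle near the original one. Its saddles $\mathsf z_\pm$ are near $(\pm1,0)$.

Set $f=f_\mu$ and $u_\pm=\Theta_\mu(\mathsf z_\pm)$. Assertion 2 follows from Theorem 3(c).

### Sojourn times

We recall Bowen's argument [Ta]. Let $-c_\pm<0<e_\pm$ be the eigenvalues at $\mathsf z_\pm$. Then $\alpha=c_+/e_-$ is close to $1$, and $\beta=c_-/e_+$ is close to $3$.

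By Hartman's theorem [Ha], a $C^2$ planar flow is $C^1$-linearizable near a hyperbolic saddle. Consider an orbit that enters a linearizing box around $\mathsf z_\pm$ at distance $\varrho$ from the stable manifold. It stays in the box for a time $t=e_\pm^{-1}\log(1/\varrho)+O(1)$. It leaves at a distance comparable to $\exp(-c_\pm t)$ from the unstable manifold. The passages between the boxes take bounded time and distort distances by bounded factors.

Since $\alpha\beta>1$, the cycle attracts an open, forward invariant collar $\mathcal W$ on its inner side. For an orbit in $\mathcal W$, the successive sojourn times satisfy
$$t_j^-=\alpha t_j^++O(1),\qquad t_{j+1}^+=\beta t_j^-+O(1),$$
and they grow geometrically.

The fraction of time spent near $\mathsf z_+$ therefore tends to $s_0=1/(1+\alpha)$ along the ends of the visits to $\mathsf z_-$. It tends to $s_1=\beta/(1+\beta)$ along the ends of the visits to $\mathsf z_+$. Between these times it is monotone up to $o(1)$. Its set of limit points is thus $[s_0,s_1]$, with $s_0$ close to $1/2$ and $s_1$ close to $3/4$.

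The time in $[0,T]$ spent outside any fixed neighbourhoods of the saddles is $O(\log T)$. Assertion 1 therefore holds for every solution in $\Theta_\mu(\mathcal W)$. It also holds for every Leray–Hopf solution that converges in $V$ to such a solution, since the growth bound makes $\Phi(u(t))$ integrable on bounded time intervals.

### An open set in $H$

Let $\mathcal V$ be the neighbourhood of $\Theta_\mu(\mathcal W)$ in $V$ given by Theorem 3(b). Fix a solution $\bar u$ in $\Theta_\mu(\mathcal W)$. By the weak–strong stability estimate [Se], every Leray–Hopf solution $u$ satisfies
$$\int_0^1\|\nabla(u-\bar u)\|^2dt\le\|u(0)-\bar u(0)\|^2\exp\Big(C\int_0^1\|\nabla\bar u\|^4dt\Big).$$

The arc $\bar u([0,1])$ is a compact subset of $\mathcal V$. Let $\mathcal O$ be a sufficiently small ball in $H$ around $\bar u(0)$. If $u(0)\in\mathcal O$, then $u(t)\in\mathcal V$ for a set of times of positive measure. Choose such a time $t_0$ from which the energy inequality holds.

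By weak–strong uniqueness, $u$ coincides after $t_0$ with the global strong solution given by Theorem 3(b). This proves assertion 1 for every Leray–Hopf solution starting in $\mathcal O$.

Finally, given such a solution and $s\in[s_0,s_1]$, choose $T_j\to\infty$ along which the fraction of time spent near $u_+$ tends to $s$. The limit of $\int_{T_j}^{T_j+1}g(T)\,dT$ along a free ultrafilter defines a generalized limit on $L^\infty(0,\infty)$. Applied to $g(T)=\langle\Phi\rangle_T$, with $\Phi$ bounded and continuous on $H$, it gives $s\Phi(u_+)+(1-s)\Phi(u_-)$. ∎
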